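\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\FS}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\sout}{^{\mathrm{out}}}
\newcommand{\sinn}{^{\mathrm{in}}}

\title{Morse Subsets and Stability in $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $n\ge 3$, every Morse subset of $\Out(F_n)$ is either
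coarsely dense or stable. In the second case, the subset quasi-isometrically
embeds in the free splitting graph. In particular, Morse subgroups of infinite
index and proper hyperbolically embedded subgroups of $\Out(F_n)$ are word
hyperbolic. This extends to $\Out(F_n)$ a dichotomy previously known for
mapping class groups and right-angled Artin groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

There are two standard ways to carry quasiconvexity from hyperbolic groups to
arbitrary finitely generated groups. A subset is \emph{Morse}, or strongly
quasiconvex, if quasi-geodesics with endpoints on it stay uniformly close to it
\cite{Tran,Gen}. It is \emph{stable} if, in addition, any two such
quasi-geodesics with the same endpoints stay uniformly close to each other
\cite{DT}. The stable subsets are exactly the Morse subsets that are hyperbolic
\cite[Proposition 4.3]{Tran}. The whole group is always Morse, and many groups
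have other non-stable Morse subsets, such as the non-hyperbolic peripheral
subgroups of a relatively hyperbolic group.

In this article we show that the outer automorphism group of a free group has
no others.

\begin{theorem}\label{thm:intro}
Let $n\ge3$. If $Y$ is a Morse subset of $\Out(F_n)$, then exactly one of the
following holds:
\begin{enumerate}
\item $Y$ is coarsely dense in $\Out(F_n)$;
\item $Y$ is stable, and the orbit map to the free splitting graph restricts to
a quasi-isometric embedding of $Y$.
\end{enumerate}
In both cases, the constants depend only on the Morse gauge of $Y$ and the
choices of word metric and basepoint.
\end{theorem}

For subgroups, this has the following consequences.

\begin{corollary}\label{cor:subgroups}
Let $n\ge3$. A subgroup of infinite index in $\Out(F_n)$ is Morse if and only
if it is stable. Such a subgroup is word hyperbolic, and each of its infinite
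order elements has a filling attracting lamination.
\end{corollary}

\begin{corollary}\label{cor:hypemb}
For $n\ge 3$, every proper hyperbolically embedded subgroup of $\Out(F_n)$ is
stable, and hence word hyperbolic.
\end{corollary}

The equivalence of Morse and stable for subgroups of infinite index was proved
for one-ended right-angled Artin groups by Tran \cite{Tran} and Genevois
\cite{Gen}, and for mapping class groups by Kim \cite{Kim}. Russell, Spriano
and Tran extended it to Morse subsets of these and several other hierarchically
hyperbolic spaces, and they named $\Out(F_n)$ as one of the first spaces
outside that class in which to study Morse subsets \cite[Section 1.1]{RST}.
They also showed that every right-angled Coxeter group is a Morse subgroup of
infinite index in a $\mathcal{CFS}$ right-angled Coxeter group. Thus the
dichotomy is not a formal consequence of thickness, which $\Out(F_n)$ enjoys
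by work of Behrstock, Dru\c{t}u and Mosher \cite{BDM}.

Earlier work on $\Out(F_n)$ concerns subsets that are already known to be
hyperbolic. Axes of fully irreducible elements are Morse \cite{AK}, and
subgroups that quasi-isometrically embed in the free factor graph are stable
\cite{HH18,ADT}. Hamenst\"adt has announced a characterization of the stable
subgroups; see \cite{ADT}. To our knowledge, it was open whether a Morse
subgroup of infinite index must be hyperbolic.

The heuristic for Theorem~\ref{thm:intro} is as follows. The group is covered
by the cosets of the stabilizer of a non-separating free splitting. These
cosets behave like products, and any two are joined by a chain of cosets with
unbounded coarse overlaps. A Morse subset that meets one of them in a large
set must absorb it, then its neighbors, and eventually the whole group. A
Morse subset that meets none of them in a large set ought to be undistorted in
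the graph obtained by coning them off. That graph is quasi-isometric to the
free splitting graph, which is hyperbolic by a theorem of Handel and Mosher
\cite{HM1}.

The difficulty is in the second half. For mapping class groups, it rests on
the Masur--Minsky machinery, either through hierarchy paths \cite{RST} or
through the theorem of Bestvina, Bromberg, Kent and Leininger \cite{BBKL}. A
recent general criterion of Fukaya, He, Mart\'inez-Pedroza and Matsuka
\cite[Proposition 2.8]{FHMM} assumes that the coned-off family is what they
call quasi-syllabic. In $\Out(F_n)$, Qing and Rafi showed that fold paths and
other natural paths need not be quasi-geodesics \cite{QR}.

We work with these inefficient paths anyway, using the fact that surgery of
free splittings does not increase distances in the spine of Outer space. This
forces a surgery path between two points of a Morse subset to advance along the
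subset at every scale. Adding up over all scales shows that distance in the
free splitting graph grows faster than any multiple of the logarithm of word
distance. Hyperbolicity then improves this bound to a linear one.

\section{Preliminaries}

Throughout, $n\ge3$, $F=F_n$ and $G=\Out(F)$.

\subsection{Free splittings}

By an \emph{$F$-tree} we mean a simplicial tree with an action of $F$ that has
trivial edge stabilizers and no global fixed point. A \emph{free splitting} is
a minimal $F$-tree, considered up to equivariant homeomorphism. Unless we say
otherwise, free splittings have no vertices of valence two. We say $S$
\emph{collapses onto} $S'$ if $S'$ is obtained from $S$ by collapsing an
invariant, possibly empty, set of edges.

An edge $e$ of an $F$-tree $T$ cuts $T$ into two half-trees. For a half-tree
$H$ and a vertex $p$, the set $\{g\in F: gp\in H\}$ has finite coboundary in a
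Cayley graph of $F$, and changing $p$ alters it by a finite set. It therefore
accumulates on a clopen subset of $\partial F$ that is independent of $p$. We
call this subset a \emph{side} of $e$. The two sides of $e$ partition
$\partial F$, and both are non-empty exactly when $e$ lies in the minimal
subtree. If $A$ is a subtree not containing $e$, the side \emph{facing} $A$ is
the side of the half-tree that contains $A$. Two edges, possibly of different
trees, \emph{cross} if each side of one meets each side of the other.

Let $\Par(T)$ be the set of partitions of $\partial F$ given by the edges of the
minimal subtree of $T$. We will use the following standard facts. A free
splitting $S$ is determined by $\Par(S)$, distinct edges of $S$ give distinct
partitions, and $S$ collapses onto $S'$ if and only if
$\Par(S')\subseteq\Par(S)$.

The \emph{free splitting graph} $\FS$ has a vertex for each free splitting, and
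an edge between distinct splittings when one collapses onto the other. The
\emph{spine} $\K$ is the full subgraph on the splittings where $F$ acts freely.
A splitting that collapses onto a vertex of $\K$ is itself in $\K$. We write
$d$ for the path metric of $\K$ and $d_\FS$ for that of $\FS$, so that
$d_\FS\le d$.

The graph $\K$ is connected and locally finite, and $G$ acts on it properly and
cocompactly \cite{CV}. A \emph{rose} is a vertex of $\K$ given by the Cayley
tree of a basis of $F$. Fix a basis $a_1,\dots,a_{n-1},t$ with rose $o$. The
map $g\mapsto go$ is a quasi-isometry from $G$ to $\K$ whose image consists of
roses.

The next theorem is due to Handel and Mosher \cite{HM1}. The version we use is
in \cite[Appendix]{BF} and \cite[Theorem 2.1]{Hor}.

\begin{theorem}\label{thm:folds}
The graph $\FS$ is hyperbolic. Further, there exists $\kappa=\kappa(n)$ with
the following property. Let $T_0\to T_1\to\dots\to T_m$ be equivariant maps
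between subdivisions of vertices of $\K$, each sending edges to edges. Suppose
that at every vertex of $T_0$, there are two directions with distinct images in
$T_m$. Then for all $i\le j\le k$,
\begin{equation}\label{eq:reverse}
d_\FS(T_i,T_k)\ge d_\FS(T_i,T_j)+d_\FS(T_j,T_k)-\kappa.
\end{equation}
\end{theorem}

To match this with the cited statements, factor each map into Stallings folds.
The $T_i$ then lie in order on an optimal liberal folding path. Such paths are
uniform reparameterized quasi-geodesics in $\FS$, and \eqref{eq:reverse}
follows from hyperbolicity.

\subsection{Morse subsets and asymptotic cones}

\begin{definition}[Morse and stable subsets]
Let $M\colon[1,\infty)\to[0,\infty)$ be a function, called a \emph{gauge}. A
non-empty subset $Y$ of a geodesic space is \emph{$M$-Morse} if every
$(Q,Q)$-quasi-geodesic with endpoints in $Y$ lies in the $M(Q)$-neighborhood of
$Y$. It is \emph{stable} if, in addition, any two $(Q,Q)$-quasi-geodesics with
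the same endpoints in $Y$ are at Hausdorff distance bounded in terms of $Q$.
\end{definition}

Both properties are preserved by quasi-isometries, with control on the
constants. We can therefore work with subsets of $Go\subseteq\K$. We will use
the following theorem of Arzhantseva, Cashen, Gruber and Hume.

\begin{theorem}[{\cite[Theorem 1.4 and Section 4]{ACGH}}]\label{thm:acgh}
For each gauge $M$ there is a non-decreasing sublinear function $\rho$ so that
the following holds for every $M$-Morse set $Y$ of vertices of $\K$. If
$d(x,x')\le d(x,Y)$, then any closest points of $Y$ to $x$ and to $x'$ are at
distance at most $\rho(d(x,Y))$ from each other. \qed
\end{theorem}

Fix a non-principal ultrafilter $\omega$. Assertions about the terms of a
sequence are meant for $\omega$-almost every index.

\begin{definition}[$M$-cone]
An \emph{$M$-cone} consists of $M$-Morse subsets $Y_i\subseteq Go$, scales
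$\lambda_i\to\infty$, and basepoints in $\K$ at distance $O(\lambda_i)$ from
$Y_i$. We write $\K_\omega$ for the corresponding asymptotic cone of $\K$, and
$Y_\omega$ for the limit of the $Y_i$. For $x=\lim x_i$ in $\K_\omega$, we set
$\pi(x)=\lim p_i$, where $p_i$ is a closest point of $Y_i$ to $x_i$.
\end{definition}

We call a subset $Z$ of a metric space \emph{uncut} if for all $x,y\in Z$ and
every point $m\ne x,y$, some path in $Z$ joins $x$ to $y$ and avoids $m$.

\begin{lemma}\label{lem:cone}
In any $M$-cone, the following hold.
\begin{enumerate}
\item\label{c1} The map $\pi$ is well defined and $4$-Lipschitz, and
$d(x,\pi(x))=d(x,Y_\omega)$.
\item\label{c2} If $d(x,x')<d(x,Y_\omega)$, then $\pi(x)=\pi(x')$.
\item\label{c3} A path starting at $x$ passes through $\pi(x)$ if it meets
$Y_\omega$ or if $\pi$ is not constant along it.
\item\label{c4} If $Z$ is uncut and $\pi$ is not constant on $Z$, then
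$Z\subseteq Y_\omega$.
\item\label{c5} If $x=\lim x_i$ and $y_i$ is any point of $Y_i$, then there are
points $u_i$ on geodesics $[x_i,y_i]$ with $\lim u_i=\pi(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p,p'$ be closest points of $Y_i$ to $z,z'\in\K$. If $d(z,z')>d(z,Y_i)$,
then $d(p,p')\le4d(z,z')$ by the triangle inequality. Otherwise
$d(p,p')\le\rho(d(z,Y_i))$. Since $\rho$ is sublinear, this gives
(\ref{c1}) and (\ref{c2}).

By (\ref{c2}), $\pi$ is locally constant outside the closed set $Y_\omega$.
Hence $\pi$ equals $\pi(x)$ along a path from $x$ until the path first meets
$Y_\omega$. By continuity, the first point of $Y_\omega$ on the path is
$\pi(x)$. This proves (\ref{c3}).

For (\ref{c4}), suppose $z\in Z\setminus Y_\omega$, and choose $z'\in Z$ with
$\pi(z')\ne\pi(z)$. Neither $z$ nor $z'$ equals $\pi(z)$, so some path from $z$
to $z'$ avoids $\pi(z)$. This contradicts (\ref{c3}).

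For (\ref{c5}), let $p_i$ be a closest point of $Y_i$ to $x_i$, and let $v_i$
be a closest point of $[x_i,y_i]$ to $p_i$. The path $[p_i,v_i]\cup[v_i,y_i]$
is a $(3,0)$-quasi-geodesic, so $d(v_i,Y_i)\le M(3)$. Also,
$d(x_i,v_i)\le2d(x_i,p_i)=O(\lambda_i)$. Thus the segments $[x_i,v_i]$ converge
to a path from $x$ to $Y_\omega$, and (\ref{c3}) applies.
\end{proof}

\subsection{Statement of main theorem}

We say $Y\subseteq Go$ is \emph{$D$-dense} if every point of $Go$ is within
distance $D$ of $Y$. Our main result is the following quantitative form of
Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:main}
For each gauge $M$ there exists $D=D(M,n)$ so that every $M$-Morse subset
$Y\subseteq Go$ satisfies one of the following.
\begin{enumerate}
\item $Y$ is $D$-dense.
\item $d_\FS(h,h')\le d(h,h')\le D\,d_\FS(h,h')$ for all $h,h'\in Y$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:surgery} sets up surgery of free splittings. In
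Section~\ref{sec:dense} we give a sufficient condition for Item~(1), and in
Section~\ref{sec:stable} we show that Item~(2) holds whenever Item~(1) fails.
The results of the introduction are deduced in Section~\ref{sec:applications}.

\section{Surgery on free splittings}\label{sec:surgery}

We now describe a version for trees of Hatcher's surgery on sphere systems
\cite{Hat}. The gluing is modeled on the geometric trees of Gaboriau and Levitt
\cite{GL}, and the admissibility condition on Guirardel's core \cite{Gui}.
Proposition~\ref{prop:transport} is a relative of the combing constructions of
\cite{HM1} and of the use of surgery in \cite{HOP}. We give complete proofs,
because we need estimates with no multiplicative error.

\subsection{Patterns and surgeries}

Fix a free splitting $B$.

\begin{definition}[Surgery along $B$]
A \emph{pattern} on an $F$-tree $T$ is an equivariant assignment $A$ of a
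non-empty subtree $A_\sigma\subseteq T$ to each edge $\sigma$ of $B$. Take a
copy $\{v\}\times T$ of $T$ for each vertex $v$ of $B$. Let $\widehat T(A)$ be
obtained from these copies by identifying $(v,p)$ with $(v',p)$ whenever
$\sigma=[v,v']$ is an edge and $p\in A_\sigma$.

The pattern is \emph{admissible} if, for every $\sigma$ and every edge $e$ of
$T$ not in $A_\sigma$, the side of $e$ facing $A_\sigma$ is not a proper subset
of a side of $\sigma$. We also apply this term to the individual subtrees
$A_\sigma$. If $T$ is a free splitting and $A$ is admissible, we call the
minimal subtree $W(A)$ of $\widehat T(A)$ a \emph{surgery of $T$ along $B$}.
\end{definition}

The space $\widehat T(A)$ is a tree, since it consists of trees glued along
subtrees in the pattern of the tree $B$. The projection
$\widehat T(A)\to T$ is equivariant for the diagonal action and sends edges to
edges. Hence $\widehat T(A)$ is an $F$-tree, and every surgery of a vertex of
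$\K$ is a vertex of $\K$.

We first compute $\Par(\widehat T(A))$. For an edge $e$ of $T$, let $B_e$ be the
subgraph of $B$ consisting of all vertices and those edges $\sigma$ with
$e\subseteq A_\sigma$. The edges of $\widehat T(A)$ over $e$ correspond to the
components $K$ of $B_e$, and we write them as $(e,K)$. The sides of $(e,K)$ are
naturally labeled by the sides of $e$. Let $\partial K$ be the set of edges of
$B$ with exactly one endpoint in $K$. For $\sigma\in\partial K$, write
$\sigma\sinn$ for the side facing $K$ and $\sigma\sout$ for the other side.

\begin{lemma}\label{lem:sides}
Let $\xi\in\partial F$ be the attracting fixed point of a non-trivial $g\in F$.
If $\xi\in\sigma\sout$ for some $\sigma\in\partial K$, then the side of $(e,K)$
containing $\xi$ is labeled by the side of $e$ facing $A_\sigma$. Otherwise, it
is labeled by the side of $e$ containing $\xi$.
\end{lemma}

\begin{proof}
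If $v\in K$, then $(e,K)$ divides $\{v\}\times T$ as $e$ divides $T$. If
$\sigma\in\partial K$, then the union of the copies of $T$ beyond $\sigma$ is
connected and does not contain $(e,K)$. It contains a copy of $A_\sigma$ lying
over $K$, so it lies in the half-tree labeled by the side facing $A_\sigma$.

Choose a vertex $v$ of $B$ that is fixed by $g$ or lies on its axis. For large
$k$, either all $g^kv$ lie beyond a single $\sigma\in\partial K$, or they all
lie in $K$. In the first case $\xi\in\sigma\sout$, and in the second $\xi$ lies
in no $\sigma\sout$. The lemma follows by considering the points $g^k(v,p)$ for
a vertex $p$ of $T$.
\end{proof}

Attracting fixed points are dense in $\partial F$, so Lemma~\ref{lem:sides}
determines the partition of $(e,K)$. Define the \emph{position} of $e$ to be
the function that records, for each $\sigma$, whether $e\subseteq A_\sigma$
and, if not, which side of $e$ faces $A_\sigma$. We have shown:
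\begin{quote}
$(\ast)$ The partitions given by the edges over $e$ depend only on the
partition of $e$ and the position of $e$.
\end{quote}

\begin{proposition}\label{prop:transport}
Let $S_0,\dots,S_m$ be an edge path in $\FS$, and let $S_0'$ be a surgery of
$S_0$ along $B$. There exist surgeries $S_j'$ of $S_j$ along $B$ so that $S_j'$
collapses onto $S_{j\pm1}'$ whenever $S_j$ collapses onto $S_{j\pm1}$. In
particular, if $x,y\in\K$, then each surgery of $x$ is within distance $d(x,y)$
in $\K$ of a surgery of $y$.
\end{proposition}

\begin{proof}
Let $q\colon T\to T'$ be a collapse of free splittings. Given a pattern $A$ on
$T$, let $A'_\sigma=q(A_\sigma)$. Given instead a pattern $A'$ on $T'$, let
$A_\sigma=q^{-1}(A'_\sigma)$. In both cases, each edge of $T'$ has the same
partition and position as its lift to $T$. By $(\ast)$, $W(A)$ collapses onto
$W(A')$.

It remains to check admissibility. It passes from $A$ to $A'$ because the
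conditions on $A'$ are among the conditions on $A$. Suppose $A'$ is admissible
and $A_\sigma=q^{-1}(A'_\sigma)$. The only new conditions come from collapsed
edges $e$ outside $A_\sigma$. For such an edge, $q(e)$ is a vertex outside
$A'_\sigma$. Let $e'$ be the first edge of the path from $q(e)$ to $A'_\sigma$.
The side of $e$ facing $A_\sigma$ contains the side of $e'$ facing $A'_\sigma$.
The latter is not a proper subset of a side of $\sigma$, so neither is the
former.

We can now carry a pattern defining $S_0'$ along the path one edge at a time.
\end{proof}

\begin{proposition}\label{prop:nocross}
Let $A$ be an admissible pattern on a free splitting $T$. If each $A_\sigma$
contains every edge of $T$ that crosses $\sigma$, then $W(A)=T$. In particular,
if no edge of $T$ crosses an edge of $B$, then $T$ is its only surgery along
$B$.
\end{proposition}

\begin{proof}
We show that each edge $(e,K)$ either has the partition of $e$ or has an empty
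side. For $\sigma\in\partial K$, let $N_\sigma$ be the side of $e$ facing
$A_\sigma$ and let $E_\sigma$ be the other side. Since $e$ does not cross
$\sigma$, one of these is contained in a side of $\sigma$. If $N_\sigma$ is,
then it equals that side by admissibility, and $E_\sigma$ equals the other. In
every case, $E_\sigma\subseteq\sigma\sinn$ or $E_\sigma\subseteq\sigma\sout$.

Suppose $E_\sigma\subseteq\sigma\sinn$ for all $\sigma\in\partial K$. Then
$\sigma\sout\subseteq N_\sigma$ for all such $\sigma$, and
Lemma~\ref{lem:sides} says that $(e,K)$ has the partition of $e$.

Suppose instead that $E_\sigma\subseteq\sigma\sout$ for some $\sigma$. For any
other $\tau\in\partial K$, we have
$E_\sigma\subseteq\sigma\sout\subsetneq\tau\sinn$. By admissibility,
$E_\sigma$ does not face $A_\tau$, so $N_\tau=N_\sigma$. Since also
$\sigma\sinn\subseteq N_\sigma$, Lemma~\ref{lem:sides} puts every attracting
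fixed point on the side labeled $N_\sigma$. The other side is thus empty.

Finally, $W(A)$ maps onto $T$ because $T$ is minimal. Every edge $e$ of $T$
therefore has an edge of $W(A)$ over it, and $\Par(W(A))=\Par(T)$.
\end{proof}

\begin{corollary}\label{cor:monotone}
Let $w$ be a surgery of $x\in\K$ along $B$.
\begin{enumerate}
\item If $B\in\K$, then $d(w,B)\le d(x,B)$.
\item If $d_\FS(x,B)=r\ge1$, then $d_\FS(x,w)\le2r-2$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:nocross}, a splitting that is equal or adjacent to $B$
is its only surgery. For (1), apply Proposition~\ref{prop:transport} to a
geodesic of $\K$ from $x$ to $B$. For (2), apply it to the first $r-1$ edges of
a geodesic of $\FS$ from $x$ to $B$. This shows that $w$, like $x$, is within
$r-1$ of the penultimate vertex.
\end{proof}

\subsection{Surgery sequences}

\begin{proposition}\label{prop:sequence}
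For each $x\in\K$ there exist surgeries $x=w_0,w_1,\dots,w_m$ of $x$ along $B$
and a vertex $U\in\K$ such that:
\begin{enumerate}
\item $d(w_j,w_{j+1})\le2$ for all $j$;
\item $U$ collapses onto both $w_m$ and $B$;
\item if $B$ is a rose, then the $w_j$ satisfy \eqref{eq:reverse}.
\end{enumerate}
\end{proposition}

We call $w_0,\dots,w_m$ a \emph{surgery sequence} with \emph{terminal vertex}
$U$.

\begin{proof}
Write $T$ for the tree $x$. The action of $F$ on the edges of $B$ is free and
has finitely many orbits, so a pattern amounts to a choice of $A_\sigma$ for
one $\sigma$ in each orbit.

The tree $T$ is locally finite with boundary $\partial F$, and the sides of
$\sigma$ are clopen. Hence, if $A_\sigma$ is a large enough ball, then for each
edge $e$ outside $A_\sigma$, the side of $e$ not facing $A_\sigma$ lies in a
side of $\sigma$. Such an edge does not cross $\sigma$, and its side facing
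$A_\sigma$ contains a whole side of $\sigma$. This pattern is thus admissible,
and $W(A)=T$ by Proposition~\ref{prop:nocross}. We will prune it one leaf at a
time.

\begin{claim}\label{claim:prune}
A finite admissible subtree $A_\sigma$ with at least one edge has a leaf whose
removal leaves an admissible subtree.
\end{claim}

\begin{proof}
Removing a leaf $v$ and its edge $e$ adds one condition, which concerns the
side of $e$ not facing $v$. For two distinct leaves, these two sides cover
$\partial F$. They therefore cannot both be proper subsets of sides of
$\sigma$.
\end{proof}

\begin{claim}\label{claim:step}
If $A'$ is obtained from $A$ by equivariantly removing a leaf edge $e$ from one
$A_\sigma$, then $d(W(A),W(A'))\le2$.
\end{claim}

\begin{proof}
Subdivide each edge of $T$ in half. Let $A''$ be the pattern on the subdivided
tree in which only the outer half of $e$ is removed. The position of the inner
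half of $e$ for $A''$ is the position of $e$ for $A$. The position of the outer
half for $A''$ is the position of $e$ for $A'$. Edges outside the orbit of $e$
have the same position for all three patterns. By $(\ast)$, the vertex $W(A'')$
of $\K$ collapses onto both $W(A)$ and $W(A')$.
\end{proof}

By the two claims, we can prune until every $A_\sigma$ is a vertex, and the
resulting surgeries satisfy (1). For the last pattern, join $(v,A_\sigma)$ to
$(v',A_\sigma)$ by a new edge instead of identifying them. This produces a free
$F$-tree that collapses onto both $\widehat T(A)$ and $B$. Its minimal subtree
$U$ satisfies (2).

Now suppose $B$ is the Cayley tree of a basis $b_1,\dots,b_n$. Choose a vertex
$p\in T$ minimizing $\sum_k d_T(p,b_kp)$. Let $f\colon B\to T$ be the
equivariant map that sends each vertex $g$ to $gp$ and is injective on edges.
Suppose $\ell$ of the $2n$ segments $[p,b_k^{\pm1}p]$ begin with the same edge.
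Moving $p$ across that edge changes the sum by at most $2n-2\ell$, so
$\ell\le n$. Thus at most $n$ directions at any vertex of $B$ have the same
image. In particular, each oriented edge of $B$ begins a ray on which $f$ is
injective.

\begin{claim}
For each edge $\sigma$ of $B$, the segment $f(\sigma)$ is admissible.
\end{claim}

\begin{proof}
Otherwise, there is an edge $e$ outside $f(\sigma)$ whose side facing
$f(\sigma)$ is disjoint from a side $\sigma^-$ of $\sigma$. Let $v$ be the
endpoint of $\sigma$ in the half-tree of $\sigma^-$. Each of the other $2n-1$
edges at $v$ begins a ray on which $f$ is injective. This ray converges to a
point of $\sigma^-$, so its image passes through $e$. Hence these $2n-1>n$
directions all map to the direction at $f(v)$ pointing toward $e$, a
contradiction.
\end{proof}

A subtree containing an admissible subtree is admissible. We may therefore
start with balls containing the $f(\sigma)$, prune them to the $f(\sigma)$, and
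then prune to vertices $f(m_\sigma)$ with $m_\sigma\in\sigma$. For each pattern
$A$ in this process, define $f_A\colon B\to\widehat T(A)$ as follows. If
$\sigma=[v,v']$, use $f$ to map $[v,m_\sigma]$ into $\{v\}\times T$ and
$[m_\sigma,v']$ into $\{v'\}\times T$. This is continuous because
$f(m_\sigma)\in A_\sigma$.

The map $f_A$ lifts $f$, so its image is a cocompact invariant subtree with no
leaves. The image is therefore $W(A)$. When $A'$ is a pruning of $A$, the
natural map $\widehat T(A')\to\widehat T(A)$ carries $f_{A'}$ to $f_A$. After
subdividing $B$, we obtain maps $B\to w_m\to\dots\to w_0$ to which
Theorem~\ref{thm:folds} applies. This proves (3).
\end{proof}

\section{The coarsely dense case}\label{sec:dense}

We now give a sufficient condition for a Morse subset to be coarsely dense. Let
$F'=\langle a_1,\dots,a_{n-1}\rangle$, and let $S_*$ be the one-edge
non-separating splitting with vertex group $F'$. Define
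\[
P=\{\Phi\in\Aut(F):\Phi(F')=F'\text{ and }\Phi(t)\in tF'\}
\cong F'\rtimes\Aut(F').
\]
This group embeds in $G$ as a subgroup of index two in the stabilizer of $S_*$.
It is undistorted in $G$ by \cite[Theorem 7]{HM2}; see also
\cite[Theorem 3.1]{HH15}. We call the sets $gPo\subseteq\K$ \emph{regions}.

\begin{theorem}\label{thm:dense}
For each gauge $M$ there exists $r_0$ so that the following holds in every
$M$-cone. If $\pi$ is not constant on the limit of some sequence of regions,
then $Y_i$ is $r_0$-dense.
\end{theorem}

We first show that limits of regions satisfy the hypothesis of
Lemma~\ref{lem:cone}(\ref{c4}).

\begin{lemma}\label{lem:uncut}
Every asymptotic cone of $P$ is uncut. Hence every non-empty limit of regions
in $\K_\omega$ is uncut.
\end{lemma}

\begin{proof}
The group $P$ preserves both $F'$ and $tF't^{-1}$. Restricting to these
subgroups gives homomorphisms $p_1,p_2\colon P\to\Aut(F')$. If $p_1(\Phi)=1$
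and $\Phi(t)=ta$, then $p_2(\Phi)$ is conjugation by $a$. As $F'$ has trivial
center, the normal subgroups $\ker p_1$ and $\ker p_2$ intersect trivially, and
so they commute.

Let $u\in P$ conjugate $F'$ by $a_1$ and send $t$ to $ta_1^{-1}$. Let $v\in P$
fix $F'$ and send $t$ to $ta_1$. Then $u\in\ker p_2$ and $v\in\ker p_1$. Infinite
cyclic subgroups of $G$ are undistorted \cite{Ali}, and $\Aut(F')$ embeds in
$P$. Thus $\langle u\rangle$ and $\langle v\rangle$ are undistorted in $P$, and
$\langle p_1(u)\rangle$ is undistorted in $\Aut(F')$.

Let $x=\lim x_i$, $y=\lim y_i$ and $m\ne x,y$ be points of an asymptotic cone
of $P$ with scales $\lambda_i$. For $s\in\mathbb R$, write
$xu^s=\lim x_iu^{\lfloor s\lambda_i\rfloor}$, and similarly for $v$. The lines
$s\mapsto xu^s$ and $s\mapsto yv^s$ are injective. After possibly inverting $u$
and $v$, their restrictions to $s\ge0$ avoid $m$.

For $k,l>0$, the sequences
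\[
\alpha=\bigl(x_iu^{\lfloor k\lambda_i\rfloor}x_i^{-1}\bigr),\qquad
\beta=\bigl(y_iv^{\lfloor l\lambda_i\rfloor}y_i^{-1}\bigr)
\]
act on the cone by left multiplication as commuting isometries. Fix a geodesic
$c$ from $x$ to $y$. We choose $k$ large, then $l$ large, and concatenate the
following five paths.
\begin{enumerate}
\item The path $xu^s$, $0\le s\le k$, from $x$ to $\alpha x$. It avoids $m$.
\item The path $\alpha c$ from $\alpha x$ to $\alpha y$. It stays within
$d(x,y)$ of $xu^k$, so it avoids $m$ for large $k$.
\item The path $\alpha yv^s$, $0\le s\le l$, from $\alpha y$ to
$\alpha\beta y$. The Lipschitz map of cones induced by $p_1$ is constant on
this path. Its value is at a distance from $p_1(xu^k)$ that is bounded
independently of $k$. For large $k$, this value is not $p_1(m)$.
\item The path $\beta c'$ from $\beta\alpha y=\alpha\beta y$ to $\beta y$, where
$c'$ follows (2) and (1) backwards and then follows $c$. The length of $c'$ is
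independent of $l$ and $\beta y=yv^l$, so this path avoids $m$ for large $l$.
\item The path $yv^s$, traversed from $s=l$ to $s=0$. It avoids $m$.
\end{enumerate}
This proves the first assertion. The second follows because $P$ is undistorted.
\end{proof}

We now pass from one region to all the others. This is thick chaining in the
sense of \cite{BDM}, which Tran \cite{Tran} and Kim \cite{Kim} also use for
Morse subgroups. As in Putman's connectivity lemma \cite{Put} and its
application to product regions in \cite{RV}, it is enough to check one
generator at a time.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $\Sigma$ consist of $1$, a finite symmetric generating set for $P$, and the
involution exchanging $a_{n-1}$ and $t$. The group generated by $\Sigma$
contains Nielsen's generators, so it is $G$. Let $v$ be the automorphism
$t\mapsto ta_1$ as above. Its conjugate by the involution is
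$a_{n-1}\mapsto a_{n-1}a_1$, which lies in $P$ because $n\ge3$. Hence
$v\in P\cap sPs^{-1}$ for every $s\in\Sigma$.

Say that $Y$ \emph{absorbs} $(g,r)$ if each point of $gPo$ within $r$ of $go$ is
within $r/10$ of $Y$.

\begin{claim}\label{claim:absorb}
There exists $r_0=r_0(M)>0$ with the following property. If an $M$-Morse subset
of $Go$ absorbs $(g,r)$ and $r\ge r_0$, then it absorbs $(gs,r')$ for all
$s\in\Sigma$ and $r'\in[r/2,r]$.
\end{claim}

\begin{proof}
If not, there are counterexamples $Y_i,g_i,r_i,r_i'$ with $r_i\to\infty$ and
with $s$ fixed. Form the $M$-cone with scales $r_i$ and basepoints $g_io$. Let
$Z$ and $Z'$ be the limits of $g_iPo$ and $g_isPo$.

The set $Z$ contains the basepoint and a point at distance $1/2$ from it. Both
are within $1/10$ of $Y_\omega$, so they have different images under $\pi$.
Lemmas~\ref{lem:uncut} and~\ref{lem:cone}(\ref{c4}) give $Z\subseteq Y_\omega$.

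For every integer $k$, the point $g_iv^ko\in g_iPo$ is at distance $d(o,so)$
from $g_iv^kso\in g_isPo$. Thus $Z\cap Z'$ contains the limit of
$g_i\langle v\rangle o$, which has more than one point. The map $\pi$ is the
identity on $Z$, so it is not constant on $Z'$. Hence $Z'\subseteq Y_\omega$.

However, $g_isPo$ has a point within $r_i$ of $g_iso$ that is at distance more
than $r_i/20$ from $Y_i$. These points converge to a point of
$Z'\setminus Y_\omega$, a contradiction.
\end{proof}

Suppose now that $\pi$ is not constant on the limit $Z$ of the regions $g_iPo$.
Then $Z\subseteq Y_\omega$. Choose the coset representatives so that
$\lim g_io$ is a point of $Z$. It follows that $Y_i$ absorbs
$(g_i,\lambda_i)$. Repeated use of Claim~\ref{claim:absorb} with $s=1$ shows that
$Y_i$ absorbs $(g_i,r_0)$. Repeated use with $r=r'=r_0$ then shows that $Y_i$
absorbs $(g,r_0)$ for every $g\in G$. In particular, $Y_i$ is $r_0$-dense.
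\end{proof}

\section{The stable case}\label{sec:stable}

Fix a gauge $M$, and let $r_0$ be as in Theorem~\ref{thm:dense}. We call an
$M$-Morse subset of $Go$ \emph{sparse} if it is not $r_0$-dense. The following
theorem completes the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:stable}
There exists $D=D(M,n)$ so that $d(h,h')\le D\,d_\FS(h,h')$ whenever $Y$ is
sparse and $h,h'\in Y$.
\end{theorem}

We postpone the proof until we have established two weaker estimates.

\subsection{Points at bounded distance in the free splitting graph}

Theorem~\ref{thm:dense} says that regions have trivial projection to the limit
of sparse sets. We extend this to all bounded subsets of $\FS$. One cannot
simply apply Theorem~\ref{thm:dense} along a short path in $\FS$, since the
intermediate regions may be too far away to appear in the cone. We use surgery
to get around this.

\begin{proposition}\label{prop:bounded}
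Consider an $M$-cone in which the $Y_i$ are sparse, and let $x=\lim x_i$ and
$y=\lim y_i$. If $d_\FS(x_i,y_i)\le L$ for some constant $L$, then
$\pi(x)=\pi(y)$.
\end{proposition}

\begin{proof}
We begin with two special cases.

\begin{claim}\label{claim:nonsep}
If $x_i$ and $y_i$ collapse onto a common one-edge non-separating splitting,
then $\pi(x)=\pi(y)$.
\end{claim}

\begin{proof}
The common collapse is $g_iS_*$ for some $g_i\in G$. There are finitely many
$G$-orbits of vertices of $\K$, and each vertex has finitely many collapses.
The vertices that collapse onto $S_*$ therefore form finitely many $P$-orbits.
Hence $x_i$ and $y_i$ are uniformly close to $g_iPo$, and
Theorem~\ref{thm:dense} applies.
\end{proof}

\begin{claim}\label{claim:common}
If $x_i$ and $y_i$ have any common collapse, then $\pi(x)=\pi(y)$.
\end{claim}

\begin{proof}
By Claim~\ref{claim:nonsep}, we may assume that the common collapse is a
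one-edge separating splitting $S_i$. Each vertex of $S_i/F$ is the image of a
subgraph of $x_i/F$ containing a loop, and likewise for $y_i/F$. Choose a
non-separating edge of $x_i/F$ over one vertex of $S_i/F$, and a non-separating
edge of $y_i/F$ over the other. Let $X_i$ and $B_i$ be the one-edge splittings
that these edges define.

An edge of $X_i$ and an edge of $B_i$ lie over distinct vertices of $S_i$. They
thus have sides contained in opposite sides of some edge of $S_i$, so they do
not cross.

Take a surgery sequence of $x_i$ along $B_i$, with last term $w_i$ and terminal
vertex $U_i$. By Proposition~\ref{prop:nocross}, each of $X_i$ and $y_i$ is its
only surgery along $B_i$. Proposition~\ref{prop:transport} now shows that $w_i$
collapses onto $X_i$ and that $d(w_i,y_i)\le d(x_i,y_i)$. Thus the $U_i$ define
a point $U$ of the cone, and $U_i$ collapses onto both $X_i$ and $B_i$. Two
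applications of Claim~\ref{claim:nonsep} give $\pi(x)=\pi(U)=\pi(y)$.
\end{proof}

We now induct on $L$. If $L\le2$, then either $d(x_i,y_i)\le2$ or $x_i$ and
$y_i$ have a common collapse, and we are done.

Suppose $d_\FS(x_i,y_i)=L\ge3$. Choose a vertex $B_i$ of $\FS$ whose distances
to $x_i$ and $y_i$ both lie between $1$ and $\lceil L/2\rceil$. By
Corollary~\ref{cor:monotone}(2), every surgery of $x_i$ along $B_i$ is within
$L-1$ of $x_i$ in $\FS$, and similarly for $y_i$. By induction, any point of
the cone given by surgeries of the $x_i$ projects to $\pi(x)$, and any point
given by surgeries of the $y_i$ projects to $\pi(y)$.

Take surgery sequences of $x_i$ and $y_i$ along $B_i$, and set
\[
k=d(x,Y_\omega)+d(y,Y_\omega)+d(x,y)+1.
\]
Assume first that the sequence of $x_i$ has a term at distance at least
$k\lambda_i$ from $x_i$. Let $w_i$ be the first such term and let $w=\lim w_i$,
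so that $d(x,w)=k$. Proposition~\ref{prop:transport} provides surgeries $w_i'$
of $y_i$ whose limit $w'$ satisfies $d(w,w')\le d(x,y)$. Since $\pi(w)=\pi(x)$,
\[
d(w,Y_\omega)=d(w,\pi(x))\ge k-d(x,Y_\omega)>d(w,w').
\]
By Lemma~\ref{lem:cone}(\ref{c2}), $\pi(x)=\pi(w)=\pi(w')=\pi(y)$. The same
argument applies with $x$ and $y$ exchanged.

In the remaining case, both sequences stay within $k\lambda_i$ of their first
terms. Their terminal vertices then define points of the cone, which project to
$\pi(x)$ and $\pi(y)$ respectively. Both terminal vertices collapse onto $B_i$,
so Claim~\ref{claim:common} finishes the proof.
\end{proof}

\subsection{Progress at every scale}

The next lemma says that a surgery between two points of $Y$ cannot move away
from $Y$ without moving a comparable distance along $Y$. This is where we use
that Corollary~\ref{cor:monotone}(1) has no multiplicative error.

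\begin{lemma}\label{lem:advance}
In an $M$-cone, let $h_i,h_i'\in Y_i$, and let $w_i$ be a surgery of $h_i'$
along $h_i$. Suppose $h'=\lim h_i'$ and $w=\lim w_i$ are points of the cone.
Then
\[
\tfrac12 d(h',w)\le d(h',\pi(w))\le2d(h',w).
\]
\end{lemma}

\begin{proof}
The upper bound holds because $d(w,\pi(w))\le d(w,h')$. By
Lemma~\ref{lem:cone}(\ref{c5}), there are points $u_i$ on geodesics $[w_i,h_i]$
with $\lim u_i=\pi(w)$. Corollary~\ref{cor:monotone}(1) gives
\[
d(w_i,u_i)+d(u_i,h_i)=d(w_i,h_i)\le d(h_i',h_i)\le d(h_i',u_i)+d(u_i,h_i).
\]
Canceling $d(u_i,h_i)$ and taking limits, we get
$d(w,\pi(w))\le d(h',\pi(w))$. The lower bound follows from the triangle
inequality.
\end{proof}

\begin{proposition}\label{prop:superlog}
For every $\Lambda>0$ there exists $C=C(\Lambda,M,n)$ so that, for all sparse
$Y$ and all $h,h'\in Y$,
\[
d_\FS(h,h')\ge\Lambda\log_2\bigl(1+d(h,h')\bigr)-C.
\]
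\end{proposition}

\begin{proof}
Let $N=d(h,h')$. By increasing $C$, we may assume $N$ is large. Take a surgery
sequence $h'=w_0,\dots,w_m$ along the rose $h$. Since the terminal vertex
collapses onto both $w_m$ and $h$, we have $d(w_m,h)\le2$. Let
$J=\lfloor\log_5(N-2)\rfloor$. For $0\le j\le J$, let $z_j$ be the first term
of the sequence at distance at least $5^j$ from $h'$. Then
$5^j\le d(h',z_j)\le5^j+1$.

\begin{claim}
For every $L$ there exists $j_0=j_0(L,M,n)$ so that $d_\FS(z_j,z_{j+1})>L$
whenever $j_0\le j<J$.
\end{claim}

\begin{proof}
If not, there are counterexamples $Y_i,h_i,h_i',j_i$ with $j_i\to\infty$. Form
the $M$-cone with scales $5^{j_i}$ and basepoints $h_i'$. The points $z_{j_i}$
and $z_{j_i+1}$ converge to points $z$ and $z'$ at distances $1$ and $5$ from
the basepoint $h'$. Proposition~\ref{prop:bounded} gives $\pi(z)=\pi(z')$. But
Lemma~\ref{lem:advance} gives $d(h',\pi(z))\le2$ and $d(h',\pi(z'))\ge5/2$.
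\end{proof}

The points $w_0,z_{j_0},\dots,z_J,w_m$ occur in this order in the surgery
sequence. Repeated use of \eqref{eq:reverse} yields
\[
d_\FS(h,h')\ge d_\FS(w_0,w_m)-2\ge(L-\kappa)(J-j_0)-\kappa-2.
\]
The proposition follows by taking $L=\kappa+\Lambda\log_25$.
\end{proof}

The last step adapts the proof of the Morse lemma in \cite[III.H.1.7]{BH}. It
is the mechanism behind the fact that subexponentially distorted subgroups of
hyperbolic groups are quasiconvex; see \cite{Kap}.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $\delta\ge1$ be a slim triangles constant for $\FS$. Let
$\gamma\colon[0,N]\to\K$ be a geodesic from $h$ to $h'$. It lies in the
$M(1)$-neighborhood of $Y$. Applying Proposition~\ref{prop:superlog} with
$\Lambda=12\delta$ to nearby points of $Y$, we obtain $C_1=C_1(M,n)$ so that
for all integers $j,k\in[0,N]$,
\begin{equation}\label{eq:log}
12\delta\log_2(1+|j-k|)\le d_\FS(\gamma(j),\gamma(k))+C_1.
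\end{equation}

Let $\eta$ be a geodesic of $\FS$ from $h$ to $h'$. Let $c$ be a vertex of
$\eta$ that is farthest from $\gamma$ in $\FS$, and call this distance $R$. We
will bound $R$, so assume $R\ge1$.

On each side of $c$, take the vertex of $\eta$ at distance $2R$ from $c$, or
the endpoint of $\eta$ if that comes first. Call these vertices $a$ and $b$,
and let $\gamma(j)$ and $\gamma(k)$ be closest vertices of $\gamma$ to them.
Consider the path that runs from $a$ to $\gamma(j)$ along a geodesic, then
along $\gamma$ to $\gamma(k)$, and then along a geodesic to $b$. It has length
at most $2R+|j-k|$ and stays at distance at least $R$ from $c$. By
\cite[III.H.1.6]{BH},
\[
R\le\delta\log_2(2R+|j-k|)+1\le\delta\log_2(2R)+\delta\log_2(1+|j-k|)+1.
\]
Since $d_\FS(\gamma(j),\gamma(k))\le6R$, inequality \eqref{eq:log} gives
\[
R\le\delta\log_2(2R)+R/2+C_1/12+1.
\]
Hence $R\le R_0$ for some $R_0=R_0(M,n)$.

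Assign to each vertex of $\eta$ a vertex of $\gamma$ within $R_0$ of it, with
$h$ and $h'$ assigned to themselves. Adjacent vertices of $\eta$ are assigned
vertices at distance at most $2R_0+1$ in $\FS$. By \eqref{eq:log}, their
parameters differ by at most some $D=D(M,n)$. Therefore
$N\le D\,d_\FS(h,h')$.
\end{proof}

\section{Applications of the dichotomy}\label{sec:applications}

We now deduce the statements in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Identify $Y$ with its image in $\K$. By Theorem~\ref{thm:main}, either $Y$ is
coarsely dense or it quasi-isometrically embeds in $\FS$, with uniform
constants. These cases are exclusive, because $Po$ is unbounded in $\K$ and
bounded in $\FS$.

In the second case, $(Q,Q)$-quasi-geodesics with endpoints in $Y$ lie in the
$M(Q)$-neighborhood of $Y$, which also quasi-isometrically embeds in $\FS$.
They are thus uniform quasi-geodesics in the hyperbolic graph $\FS$. Two of
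them with the same endpoints are Hausdorff close in $\FS$, and hence in $\K$.
Therefore $Y$ is stable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:subgroups}]
Stable subgroups are Morse. Conversely, a Morse subgroup $H$ is finitely
generated and undistorted \cite{Tran}. If $H$ has infinite index, then it is
not coarsely dense. By Theorem~\ref{thm:intro}, $H$ is stable and its orbit map
to $\FS$ is a quasi-isometric embedding. Hence $H$ is word hyperbolic and its
infinite order elements act loxodromically on $\FS$. Handel and Mosher showed
that an outer automorphism is loxodromic on $\FS$ if and only if it has a
filling attracting lamination \cite{HM3}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hypemb}]
A hyperbolically embedded subgroup $H$ of $G$ is finitely generated and almost
malnormal \cite{DGO}, and it is Morse by a theorem of Sisto \cite{Sis}. A proper
subgroup of finite index in an infinite group is not almost malnormal. Thus $H$
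has infinite index, and Corollary~\ref{cor:subgroups} applies.
\end{proof}

For example, a Morse subgroup that contains a copy of $\mathbb Z^2$, or an
infinite order element of polynomial growth, must have finite index. Because
Theorem~\ref{thm:intro} applies to arbitrary subsets, it also restricts maps
that are not homomorphisms.

\begin{corollary}
Let $X$ be a geodesic metric space that is not hyperbolic. For $n\ge3$, every
quasi-isometric embedding $X\to\Out(F_n)$ with Morse image is a quasi-isometry.
\end{corollary}

\begin{proof}
If the image were not coarsely dense, then $X$ would quasi-isometrically embed
in $\FS$ and so be hyperbolic.
\end{proof}

\begin{remark}
The hypothesis $n\ge3$ is needed in Theorem~\ref{thm:intro}. The group
$\Out(F_2)$ is virtually free, so the cyclic subgroup generated by a Nielsen
automorphism is Morse. It has infinite index, yet it fixes a free splitting.
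\end{remark}

\begin{remark}
Russell, Spriano and Tran also ask whether Morse subsets of $\Out(F_n)$ are
contracting \cite[Question 3]{RST}. Theorem~\ref{thm:intro} reduces this
question to the case of stable subsets, but we do not answer it here.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} Y. Algom-Kfir, \emph{Strongly contracting geodesics in Outer
space}, Geom. Topol. 15 (2011).

\bibitem{Ali} E. Alibegovi\'c, \emph{Translation lengths in $\Out(F_n)$},
Geom. Dedicata 92 (2002).

\bibitem{ADT} T. Aougab, M. G. Durham and S. J. Taylor, \emph{Pulling back
stability with applications to $\Out(F_n)$ and relatively hyperbolic groups},
J. Lond. Math. Soc. 96 (2017).

\bibitem{ACGH} G. Arzhantseva, C. Cashen, D. Gruber and D. Hume,
\emph{Characterizations of Morse quasi-geodesics via superlinear divergence and
sublinear contraction}, Doc. Math. 22 (2017).

\bibitem{BDM} J. Behrstock, C. Dru\c{t}u and L. Mosher, \emph{Thick metric
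spaces, relative hyperbolicity, and quasi-isometric rigidity}, Math. Ann. 344
(2009).

\bibitem{BBKL} M. Bestvina, K. Bromberg, A. Kent and C. Leininger,
\emph{Undistorted purely pseudo-Anosov groups}, J. Reine Angew. Math. 760
(2020).

\bibitem{BF} M. Bestvina and M. Feighn, \emph{Subfactor projections}, J. Topol.
7 (2014).

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive
curvature}, Springer, 1999.

\bibitem{CV} M. Culler and K. Vogtmann, \emph{Moduli of graphs and
automorphisms of free groups}, Invent. Math. 84 (1986).

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically
embedded subgroups and rotating families in groups acting on hyperbolic
spaces}, Mem. Amer. Math. Soc. 245 (2017).

\bibitem{DT} M. G. Durham and S. J. Taylor, \emph{Convex cocompactness and
stability in mapping class groups}, Algebr. Geom. Topol. 15 (2015).

\bibitem{FHMM} T. Fukaya, H. He, E. Mart\'inez-Pedroza and T. Matsuka,
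\emph{Morse and stable subgroups via the coset intersection complex},
arXiv:2603.29158.

\bibitem{GL} D. Gaboriau and G. Levitt, \emph{The rank of actions on
$\mathbb R$-trees}, Ann. Sci. \'Ec. Norm. Sup\'er. 28 (1995).

\bibitem{Gen} A. Genevois, \emph{Hyperbolicities in CAT(0) cube complexes},
Enseign. Math. 65 (2019).

\bibitem{Gui} V. Guirardel, \emph{C\oe ur et nombre d'intersection pour les
actions de groupes sur les arbres}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).

\bibitem{HH15} U. Hamenst\"adt and S. Hensel, \emph{Spheres and projections for
$\Out(F_n)$}, J. Topol. 8 (2015).

\bibitem{HH18} U. Hamenst\"adt and S. Hensel, \emph{Stability in Outer space},
Groups Geom. Dyn. 12 (2018).

\bibitem{HM1} M. Handel and L. Mosher, \emph{The free splitting complex of a
free group, I: hyperbolicity}, Geom. Topol. 17 (2013).

\bibitem{HM2} M. Handel and L. Mosher, \emph{Lipschitz retraction and
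distortion for subgroups of $\Out(F_n)$}, Geom. Topol. 17 (2013);
arXiv:1009.5018.

\bibitem{HM3} M. Handel and L. Mosher, \emph{The free splitting complex of a
free group, II: loxodromic outer automorphisms}, Trans. Amer. Math. Soc. 372
(2019).

\bibitem{Hat} A. Hatcher, \emph{Homological stability for automorphism groups
of free groups}, Comment. Math. Helv. 70 (1995).

\bibitem{HOP} S. Hensel, D. Osajda and P. Przytycki, \emph{Realisation and
dismantlability}, Geom. Topol. 18 (2014).

\bibitem{Hor} C. Horbez, \emph{Hyperbolic graphs for free products, and the
Gromov boundary of the graph of cyclic splittings}, J. Topol. 9 (2016);
numbering as in arXiv:1408.0544.

\bibitem{Kap} I. Kapovich, \emph{The combination theorem and quasiconvexity},
Internat. J. Algebra Comput. 11 (2001).

\bibitem{Kim} H. Kim, \emph{Stable subgroups and Morse subgroups in mapping
class groups}, Internat. J. Algebra Comput. 29 (2019).

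\bibitem{Put} A. Putman, \emph{A note on the connectivity of certain complexes
associated to surfaces}, Enseign. Math. 54 (2008).

\bibitem{QR} Y. Qing and K. Rafi, \emph{Quasi-geodesics in $\Out(F_n)$ and
their shadows in sub-factors}, arXiv:1806.10121.

\bibitem{RST} J. Russell, D. Spriano and H. C. Tran, \emph{Convexity in
hierarchically hyperbolic spaces}, Algebr. Geom. Topol. 23 (2023);
arXiv:1809.09303.

\bibitem{RV} J. Russell and K. M. Vokes, \emph{Thickness and relative
hyperbolicity for graphs of multicurves}, arXiv:2010.06464.

\bibitem{Sis} A. Sisto, \emph{Quasi-convexity of hyperbolically embedded
subgroups}, Math. Z. 283 (2016).

\bibitem{Tran} H. C. Tran, \emph{On strongly quasiconvex subgroups}, Geom.
Topol. 23 (2019).

\end{thebibliography}

\end{document}
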